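\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ux}{\underline x}
\newcommand{\tO}{\tilde O}

\title[The $N$-BBM beyond the selection principle]{On the stationary empirical measure of the $N$-BBM beyond the selection principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $N$-BBM, a branching Brownian motion whose population is kept at size $N$ by removing the leftmost particle. In the stationary regime its empirical measure, seen from the leftmost particle, is known to converge to $xe^{-x}dx$. This is the minimal quasi-stationary distribution of Brownian motion with negative drift killed at $0$, the standard example of a motion which is not $\lambda$-positive. We determine the bias and the fluctuations in this law of large numbers. The proportion of particles beyond $x$ is
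\[
(1+x)e^{-x}-\frac{\pi^2\,x^3e^{-x}}{6\,(\log N+2\log\log N+S^N)^2}+o\big((\log N)^{-3}\big)
\]
in probability, uniformly in $x$, where $S^N$ does not depend on $x$ and converges in law to an explicit totally asymmetric $1$-stable variable. The fluctuations are thus of order $(\log N)^{-3}$, are not Gaussian, and are confined to one direction. On the time scale $(\log N)^2$ they converge to a moving average of a Cauchy process. The coefficient of $\log\log N$ is $2$, as opposed to the $3$ in the prediction of Brunet, Derrida, Mueller and Munier for the speed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{State of the art and motivation}

A law of large numbers for the empirical measure of a branching Markov process provides a way of sampling the quasi-stationary distribution of the underlying motion. For a long time, nearly all such laws required the motion to be $\lambda$-positive. Jonckheere and Saglietti \cite{JS} lifted this restriction for convergence in $L^2$, their main example being Brownian motion with negative drift killed at $0$. Louidor and Saglietti \cite{LS} then proved almost sure convergence in this example, as had been claimed by Kesten \cite{K}. When the motion has generator $\partial_x^2-2\partial_x$, the limit is the minimal quasi-stationary distribution
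\[
\nu(dx)=xe^{-x}\,dx,\qquad x>0 .
\]

In these results the population grows exponentially. The problem which motivates them, as explained in the introduction of \cite{JS2} (see also \cite{GJ}), is to find scaling limits for the \emph{stationary} empirical measure of systems in which selection keeps the population at a fixed size $N$. The final section of \cite{JS} also stresses the importance of controlling the error made when $\nu$ is simulated with particles.

The basic system of fixed size is the $N$-BBM, in which the leftmost particle is removed at each branching event. Much is known about the \emph{position} of systems of this kind. Brunet and Derrida \cite{BD} predicted that the speed falls short of its limit by a multiple of $(\log N)^{-2}$. This was proved in \cite{BG} for branching random walks and in \cite{MMQ} for the noisy F-KPP equation. For the $N$-BBM, the refined prediction of Brunet, Derrida, Mueller and Munier \cite{BDMM} reads
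\begin{equation}\label{eq:bdmm}
v_N\approx 2-\frac{\pi^2}{(\log N+3\log\log N)^2}.
\end{equation}
Maillard \cite{M} showed that, for a suitable initial condition and after subtracting this drift, the position converges to a L\'evy process on the time scale $(\log N)^3$.

Less is known about the \emph{shape}. On bounded time intervals the empirical measure converges to the solution of a free boundary problem \cite{DFPS,BBP}, whose slowest travelling wave is $\nu$. The statement that the stationary empirical measure converges to $\nu$ is called the selection principle. It was open for over a decade, until Berestycki and Tough \cite{BT} proved it by a compactness argument. Their proof gives no information on the size or the nature of the error.

\subsection*{Contribution}
We prove the limit theorem which follows the selection principle in the way that the central limit theorem follows the classical law of large numbers.

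We first show that, up to $(\log N)^{-7/2+o(1)}$, the error is a random multiple of one explicit signed measure (Theorem \ref{theo:shape}). We then find the law of the multiplier (Theorem \ref{theo:fluct}). It consists of a deterministic bias of order $(\log N)^{-2}$, a correction of order $\log\log N/(\log N)^3$, and a $1$-stable fluctuation of order $(\log N)^{-3}$. All constants are identified, and so is the joint law at several times.

The proof has two main ingredients. Near the leftmost particle, we treat the particle system as an approximate solution of an obstacle problem and improve its flatness over successive scales. This expresses the error through a single linear statistic of the configuration. Near the rightmost particle, where the randomness is created, we glue the corresponding test function to the critical F-KPP wave. The resulting exponential martingale gives the Laplace transform of the limit.

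In Section \ref{sec:results} we state the results and compare them with earlier work, and in Section \ref{sec:appl} we draw some consequences. Section \ref{sec:tools} collects the It\^o formulas and a priori bounds that we need. Sections \ref{sec:proof1} and \ref{sec:proof2} contain the proofs of the two theorems, and Section \ref{sec:concl} lists some open questions.

\section{Preliminaries and main results}\label{sec:results}

\subsection{Preliminaries}

The $N$-BBM is the following process $(X_1(t),\dots,X_N(t))_{t\ge0}$ in $\R^N$.
\begin{enumerate}
\item[i.] Between jumps, $dX_i=dB_i$, where the $B_i$ are independent Brownian motions with generator $\partial_x^2$.
\item[ii.] At rate $N$, the leftmost particle jumps to the position of a particle chosen uniformly among all $N$.
\end{enumerate}
Equivalently, each particle splits in two at rate $1$ and the leftmost particle is then removed. Other variances and branching rates reduce to these by scaling. We write
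\[
\ell_t:=\min_i X_i(t),\qquad u_t(x):=\frac1N\#\{i:X_i(t)>x\},\qquad \nu^N_t:=\frac1N\sum_{i=1}^N\delta_{X_i(t)-\ell_t},
\]
and we denote by $m^N_t$ the mean of the \emph{empirical measure} $\nu_t^N$.

We use the following facts for fixed $N$, proved in \cite[Theorem 1.1 and Section 2]{BT}. The process seen from $\ell_t$ has a unique stationary law. Under this law the diameter $\max_iX_i(0)-\ell_0$ is integrable, and $\E(\ell_t-\ell_0)=v_Nt$ for a constant $v_N\le2$, the speed.

Throughout the article,
\[
L:=\log N,\qquad \rho:=\log L,\qquad \Lambda:=L+2\rho,\qquad k:=\pi/\Lambda,\qquad \mu:=\sqrt{1-k^2}.
\]
We always take $N$ large. The letter $C$ denotes constants which do not depend on $N$ and may change from line to line. We write $A\lesssim B$, or $A=\tO(B)$, when $|A|\le\rho^{C}B$, so that \emph{this notation hides powers of $\log\log N$}. An event holds with high probability (w.h.p.) if its probability tends to $1$ as $N\to\infty$.

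\subsection{The shape of the error}

The tail of $\nu$ is $\nu((x,\infty))=(1+x)e^{-x}$ and its mean is $2$. Our first result says that the error in the mean determines the whole error.

\begin{theorem}\label{theo:shape}
There exists $C>0$ such that, for the stationary $N$-BBM, w.h.p.\ the function
\[
x\longmapsto\nu_0^N((x,\infty))-(1+x)e^{-x}+(2-m^N_0)\,\frac{x^3e^{-x}}6
\]
has norm at most $(\log\log N)^C(\log N)^{-7/2}$ in both $L^\infty(0,\infty)$ and $L^1(0,\infty)$.
\end{theorem}

\subsection{Stable fluctuations}

Define the process $(S^N_\theta)_{\theta\ge0}$ by
\begin{equation}\label{eq:defS}
m^N_{\theta/k^2}=2-\frac{\pi^2}{\Lambda^2}+\frac{2\pi^2}{\Lambda^3}\,S^N_\theta .
\end{equation}
Its limit involves one function and one constant. The function is
\begin{equation}\label{eq:theta}
\vartheta(\sigma):=\sum_{j\ge2}(-1)^jj^2(j^2-1)e^{-(j^2-1)\sigma}\quad(\sigma>0),\qquad \vartheta(\sigma):=0\quad(\sigma\le0),
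\end{equation}
which is a probability density (Lemma \ref{lem:theta}). The constant comes from the critical F-KPP wave, i.e.\ the decreasing solution of
\[
V''+2V'+V-V^2=0,\qquad V(-\infty)=1,\quad V(+\infty)=0 .
\]
It is classical (see e.g.\ \cite{NRR}) that $V$ is unique up to translation, and that exactly one translate satisfies
\begin{equation}\label{eq:beta}
e^xV(x)=x+\beta+o(1)\qquad\text{as }x\to+\infty
\end{equation}
for some $\beta\in\R$. We fix this translate and this $\beta$.

\begin{theorem}\label{theo:fluct}
For the stationary $N$-BBM, the finite-dimensional distributions of $S^N$ converge to those of a stationary process $S$. Its law is determined as follows: for $\lambda_1,\dots,\lambda_n>0$ and $\Theta(\sigma):=\sum_j\lambda_j\vartheta(\sigma+\theta_j)$,
\begin{equation}\label{eq:laplace}
\E\exp\Big(-\sum_{j=1}^n\lambda_jS_{\theta_j}\Big)=\exp\int_\R\Theta(\sigma)\big(\log(\pi^2\Theta(\sigma))-\beta\big)\,d\sigma .
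\end{equation}
\end{theorem}

In other words,
\[
S_\theta=\beta-2\log\pi+\int_{-\infty}^\theta\vartheta(\theta-s)\,d\mathcal L_s,
\]
where $\mathcal L$ is the spectrally positive Cauchy process with $\mathcal L_0=0$ and $\E e^{-\lambda\mathcal L_1}=\lambda^\lambda$. In particular, $S_0$ has the law of $\mathcal L_1$ (the Landau distribution) shifted by $\beta-2\log\pi-\int\vartheta\log\vartheta$. Since $S_0^N$ is tight, \eqref{eq:defS} gives $2-m_0^N=\pi^2(\Lambda+S_0^N)^{-2}+O(L^{-4})$ in probability. Together with Theorem \ref{theo:shape}, this is the formula in the abstract.

\subsection{Comparison with some previous results}

\begin{enumerate}
\item[i.] The closest result is \cite{BT}, where it is shown that $\nu_0^N\to\nu$. We are not aware of a published rate for this convergence. From \cite{BT} we use only the facts for fixed $N$ recalled above. We also borrow the idea of feeding information on the speed into the stationary law.
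\item[ii.] The works \cite{BBS,M} describe the population size, the genealogy or the position on the time scale $L^3$, for prescribed initial conditions. Our theorems concern the stationary law itself. They require the profile to a relative accuracy $o(1/L)$ at distances of order $L$ from the leftmost particle, and $o(L^{-3})$ at bounded distances. The sine-weighted statistics that we use come from \cite{K,BBS}. The picture in which particles far ahead of the front perturb it over a time of order $L^2$ is due to \cite{BDMM}, and a theta function of the type \eqref{eq:theta} describes this relaxation in \cite{M}.
\item[iii.] Maillard and Pain \cite{MP} proved $1$-stable fluctuations for the derivative martingale of branching Brownian motion without selection. The stable law has the same origin here, namely \eqref{eq:beta}. Their proof relies on the branching property, which the $N$-BBM does not have.
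\item[iv.] Products of travelling waves over the particles are the multiplicative martingales of McKean and Neveu \cite{McK,Nev}. Improving flatness by linearization is a standard method for free boundaries, see e.g.\ \cite{DS}. The versions of both that we need are proved below.
\end{enumerate}

\section{Examples and applications}\label{sec:appl}

\subsection{The rate in the selection principle}
The Wasserstein distance $W_1$ is the $L^1$ distance between tails, and $\int_0^\infty x^3e^{-x}dx=6$. Hence $W_1(\nu_0^N,\nu)=2-m_0^N+\tO(L^{-7/2})$ w.h.p., and therefore
\[
(\log N)^2\,W_1(\nu_0^N,\nu)\overset{P}{\longrightarrow}\pi^2,\qquad
\frac{\pi}{\sqrt{W_1(\nu^N_0,\nu)}}-\log N-2\log\log N\Longrightarrow S_0 .
\]

\subsection{Simulating the quasi-stationary distribution}
For a Lipschitz function $f$, put $\mathsf b(f):=\frac16\int_0^\infty f'(x)x^3e^{-x}dx$. Integrating by parts, we obtain
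\[
(\log N)^3\left(\nu_0^N(f)-\nu(f)+\frac{\pi^2\,\mathsf b(f)}{(\log N+2\log\log N)^2}\right)\Longrightarrow 2\pi^2\,\mathsf b(f)\,S_0,
\]
jointly for any finite family of functions $f$. The errors of different observables are thus asymptotically proportional to one another, and their limit has infinite mean when $\mathsf b(f)\neq0$.

\subsection{Typical and average behavior}
By \cite{BT}, $\E(m_0^N)=v_N$. Hence \eqref{eq:bdmm} is a statement about the average of $m_0^N$, while Theorem \ref{theo:fluct} shows that its typical value has $2\log\log N$ in place of $3\log\log N$. Heuristically the two agree: $P(S_0>s)\sim1/s$, and if this tail persists up to $s\approx\log N$, it contributes one more $\log\log N$ to the average. We neither use nor prove this last assertion.

\section{It\^o formulas and a priori bounds}\label{sec:tools}

\subsection{It\^o formulas}
Given $a\in\R$, we observe the system from the line $\gamma_0(t):=a+2\mu t$. Put
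\[
x_i(t):=X_i(t)-\gamma_0(t),\qquad \ux(t):=\ell_t-\gamma_0(t),\qquad \phi_t(x):=e^{\mu x}u_t(\gamma_0(t)+x).
\]
Primes denote space derivatives. Let $\A:=\partial_t+\partial_x^2-2\mu\partial_x+1$. If $g(t,x)$ is $C^1$, and piecewise $C^2$ in $x$, then
\begin{equation}\label{eq:ito}
d\sum_ig(t,x_i)=\Big(\sum_i\A g(t,x_i)-Ng(t,\ux)\Big)dt+dM_t,
\end{equation}
where $M$ is a local martingale with
\begin{equation}\label{eq:qv}
d\langle M\rangle_t=\sum_i\Big(2g'(t,x_i)^2+\big(g(t,x_i)-g(t,\ux)\big)^2\Big)dt .
\end{equation}

Write $\langle G,\phi\rangle:=\int_0^\infty G\phi\,dx$. If $G(t,0)=0$, let $\widehat G(t,x):=\int_0^{x^+}e^{\mu y}G(t,y)\,dy$, so that $\langle G,\phi_t\rangle=N^{-1}\sum_i\widehat G(t,x_i)$. Since $\A(e^{\mu x}G)=e^{\mu x}(\partial_tG+G''+k^2G)$, we have
\begin{equation}\label{eq:AG}
\A\widehat G(t,x)=G'(t,0)\one_{\{x>0\}}+\int_0^{x^+}e^{\mu y}(\partial_tG+G''+k^2G)\,dy .
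\end{equation}
Thus \eqref{eq:ito} becomes
\begin{equation}\label{eq:itoG}
d\langle G,\phi_t\rangle=\Big(\langle\partial_tG+G''+k^2G,\phi_t\rangle+G'(t,0)\phi_t(0)-\widehat G(t,\ux)\Big)dt+\frac{dM_t}N .
\end{equation}
Note that $0\le\phi_t(0)\le1$. Finally, $Y_t:=N^{-1}\sum_ie^{\mu x_i(t)}$ satisfies
\begin{equation}\label{eq:Y}
dY_t=(k^2Y_t-e^{\mu\ux})\,dt+\frac{dM_t}N,\qquad \phi_t(x)\le Y_t,\qquad \mu\langle1,\phi_t\rangle\le Y_t\le1+\langle1,\phi_t\rangle .
\end{equation}
These formulas hold for any pair $(k,\mu)$ of nonnegative numbers with $k^2+\mu^2=1$.

\subsection{A lower bound on the speed}
The next bound is a weak form of the Brunet--Derrida correction. We include a proof in order to be self-contained.

\begin{lemma}\label{lem:speed}
$v_N\ge2-C/L^2$.
\end{lemma}

\begin{proof}
Consider the stationary process. We first bound the diameter. Let $X_{(1)}\ge\dots\ge X_{(N)}$ be the ordered positions and let $b_j$ be the average of the first $j$ of them. As a convex Lipschitz function of the positions, $b_j$ has nonnegative drift between jumps. A jump onto $X_{(i)}$ increases it by $(X_{(i)}-X_{(j)})^+/j$. Hence $\E(b_j-X_{(j)})\le v_N\le2$. Since $b_{j-1}-b_j=(b_j-X_{(j)})/(j-1)$, summing over $j$ gives $\E(X_{(1)}-X_{(N)})\le2L+4$.

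Next, let $w:=L/8$, $k_0:=\pi/w$, $\mu_0:=(1-k_0^2)^{1/2}$, and
\[
g(x):=\int_0^{x^+\wedge w}e^{\mu_0y}\,\frac{\sin k_0y}{k_0}\,dy,\qquad F_t:=\sum_ig\big(X_i(t)-\ell_0+w-2\mu_0t\big).
\]
Then $F_0=Ng(w)\ge N$. We apply \eqref{eq:ito} with $\mu_0$ in place of $\mu$ and $a=\ell_0-w$. By \eqref{eq:AG}, $\A g\ge\one_{\{x>0\}}$. The drift of $F$ is therefore nonnegative if $\ux\le0$, and at least $N-Ng(\ux)\ge N-F$ otherwise. In particular, it is nonnegative whenever $F\le N$. As $|g|,|g'|\le L^2N^{1/8}$, It\^o's formula gives
\[
\E\big[((N-F_t)^+)^2\big]\le\E\langle M\rangle_t\le CtL^4N^{5/4}.
\]
For $t=L^3$ we get $P(F_t=0)\le N^{-1/2}$. If $F_t>0$, then $X_{(1)}(t)-\ell_0\ge2\mu_0t-w\ge2t-CL$. In any case $X_{(1)}(t)-\ell_0\ge B_1(t)-B_1(0)$, because all jumps are to the right. Thus
\[
2t-CL\le\E(X_{(1)}(t)-\ell_0)\le v_Nt+2L+4,
\]
and the lemma follows.
\end{proof}

\subsection{Prepared configurations}
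We introduce the parameters
\[
T:=\rho/k^2,\qquad \Lambda_1:=\Lambda+3\log\rho,\qquad Z_*:=\frac{\Lambda^3}{2\pi^2}=\int_0^\Lambda\Big(\frac{\sin kx}k\Big)^2dx,
\]
and the following two functions of the initial configuration:
\[
Y(a):=\frac1N\sum_ie^{\mu(X_i(0)-a)},\qquad Z(a):=\int_0^\Lambda e^{\mu x}u_0(a+x)\,\frac{\sin kx}k\,dx .
\]
Given $a$, let
\[
\tau:=\inf\{t:Y_t\ge L^2\rho^2\},\qquad Q_t:=\sum_ie^{\frac32(x_i(t)-\Lambda)} .
\]
Suppose that $Y_0\le L^2\rho$. A jump at most doubles $Y$, and $e^{\mu\Lambda}=NL^2(1+O(1/L))$. Hence, for all $t\le\tau$,
\begin{equation}\label{eq:pretau}
Y_t\le2L^2\rho^2,\qquad \max_ix_i(t)<\Lambda_1,\qquad \ux(t)\le3\rho,\qquad Q_t\lesssim\sum_ie^{\mu(x_i(t)-\Lambda)}\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:moments}
Fix an initial configuration and a number $a$ such that $Y(a)\le L^2\rho$ and $Z(a)\le Z_*$. Then, for $t\le T$,
\begin{equation}\label{eq:occ}
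\E\int_0^{t\wedge\tau}Y_s\,ds\le CL^4(1+k^2t).
\end{equation}
Moreover,
\begin{equation}\label{eq:occ2}
P(\tau\le T)\le\frac C\rho,\qquad \E\int_0^{T\wedge\tau}e^{\mu\ux(s)}ds\lesssim L^2,\qquad \E\int_0^{T\wedge\tau}Q_s\,ds\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $k_1:=\pi/\Lambda_1$ and $\psi(x):=\sin(k_1x)/k_1$. On $[0,\Lambda_1]$ we have
\[
0\le\psi(x)\le\frac\pi2\,\frac{\sin kx}k\,\one_{\{x\le\Lambda\}}+3\log\rho,
\]
so $\langle\psi,\phi_0\rangle\le CL^3$. Apply \eqref{eq:itoG} to $\psi$ up to time $\tau$. Since $\widehat\psi(\ux)\ge0$ and $(k^2-k_1^2)T\to0$, Gronwall's lemma gives $\E\langle\psi,\phi_{t\wedge\tau}\rangle\le CL^3$ for $t\le T$.

Now apply \eqref{eq:itoG} to $G(x)=x(\Lambda_1-x)/2$, which satisfies $G''=-1$ and $0\le G\le CL\psi$ on $[0,\Lambda_1]$. We obtain
\[
\E\int_0^{t\wedge\tau}\langle1,\phi_s\rangle\,ds\le\langle G,\phi_0\rangle+k^2\,\E\int_0^{t\wedge\tau}\langle G,\phi_s\rangle\,ds+\Lambda_1t\le CL^4(1+k^2t),
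\]
which proves \eqref{eq:occ}. By \eqref{eq:Y},
\[
\E Y_{T\wedge\tau}+\E\int_0^{T\wedge\tau}e^{\mu\ux}ds=Y_0+k^2\,\E\int_0^{T\wedge\tau}Y_s\,ds\le CL^2\rho,
\]
and the first two bounds in \eqref{eq:occ2} follow.

For the third, take $g(x)=e^{\mu(x-\Lambda_1)}-e^{\frac32(x-\Lambda_1)}$. It is nonnegative for $x\le\Lambda_1$, and $\A g\le k^2e^{\mu(x-\Lambda_1)}-\frac14e^{\frac32(x-\Lambda_1)}$. Hence \eqref{eq:ito} gives
\[
\tfrac14\rho^{-9/2}\,\E\int_0^{T\wedge\tau}Q_s\,ds\le Ne^{-\mu\Lambda_1}\Big(Y_0+k^2\,\E\int_0^{T\wedge\tau}Y_s\,ds\Big)\le C.\qedhere
\]
\end{proof}

\begin{definition}
A configuration is \emph{prepared} if there exists $a$ with $Y(a)\le L^2\rho$ and $Z(a)=Z_*$.
\end{definition}

\begin{proposition}\label{prop:prepared}
Under the stationary law, the configuration is prepared w.h.p.
\end{proposition}

\begin{proof}
Define $a'$ by $Y(a')=L^2\rho$. The function $Y$ is decreasing, while $Z$ is continuous and vanishes for large $a$. So the configuration is prepared if $Z(a')>Z_*$. It remains to show that the event $\mathcal E:=\{Z(a')\le Z_*\}$ has vanishing probability.

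Let $s$ be uniform on $[0,k^{-2}]$ and independent of the process, and let $\Delta:=\log(Y_s/Y_0)$, which does not depend on the choice of $a$. On $\mathcal E$, Lemma \ref{lem:moments} applies with $a=a'$. It shows that, given the initial configuration, $Y_s>L^2\sqrt\rho$ has probability at most $C/\sqrt\rho\le1/2$. Therefore
\[
P(\mathcal E)\le2P\big(\Delta\le-\tfrac12\log\rho\big).
\]
On the other hand, stationarity and Lemma \ref{lem:speed} give $\E\Delta=\mu(v_N-2\mu)\E s\ge-C$, while $\E\Delta^+\le\E e^\Delta\le e$ by \eqref{eq:Y}. Hence $\E\Delta^-\le C$ and $P(\mathcal E)\le C/\log\rho$.
\end{proof}

\subsection{An approximate equation}
Let $p_t:=e^{t\partial_x^2}$ be the heat semigroup, and define
\[
f_t:=u_t\one_{\{u_t<1\}}=u_t-\one_{(-\infty,\ell_t)},\qquad \bar u_t:=p_tu_0+\int_0^tp_{t-s}f_s\,ds .
\]
For $t>0$, the function $\bar u$ is continuous and solves $\partial_t\bar u=\bar u''+f$ in the sense of distributions.

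\begin{lemma}\label{lem:hydro}
Uniformly in the initial configuration and in $a$, w.h.p.\ $|u_t(x)-\bar u_t(x)|\le N^{-1/4}$ for all $1\le t\le L^3$ and $|x-a|\le L^4$.
\end{lemma}

\begin{proof}
Let $\eta:=1/N$ and fix $(t,x)$. The process $s\mapsto p_{t-s+\eta}u_s(x)$ equals $N^{-1}\sum_ig(s,X_i(s))$ for $g(s,y):=p_{t-s+\eta}\one_{(-\infty,y)}(x)$. By \eqref{eq:ito} with $\mu=0$, its drift is $p_{t-s+\eta}f_s(x)$. Thus $p_\eta(u_t-\bar u_t)(x)$ is the terminal value of a martingale started at $0$, with jumps bounded by $1/N$. Since $|g'|\le(t-s+\eta)^{-1/2}$, its bracket is at most $CL^3/N$. By Bernstein's inequality for martingales \cite[Lemma 2.1]{vdG}, it exceeds $N^{-1/3}$ in modulus with probability at most $\exp(-N^{1/4})$. A union bound extends this to all points of a grid of mesh $N^{-3}$ in $[1,L^3]\times[a-2L^4,a+2L^4]$.

With high probability, each time cell of the grid contains at most one jump, and no $B_i$ oscillates by more than $1/N$ in it. Then $p_\eta u$ varies by at most $CN^{-1/2}$ on each cell. Since $0\le f\le1$, the function $\bar u$ is Lipschitz in $x$ and $\frac12$-H\"older in $t\in[1,L^3]$, with constant $CL^2$. Hence $|p_\eta u-\bar u|\le2N^{-1/3}$ throughout the region. Finally, $u_t$ is nonincreasing, so
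\[
p_\eta u_t(x+N^{-1/3})-N^{-1}\le u_t(x)\le p_\eta u_t(x-N^{-1/3})+N^{-1}.
\]
The Lipschitz bound on $\bar u$ now gives the claim.
\end{proof}

\section{Proof of Theorem \ref{theo:shape}}\label{sec:proof1}

By Proposition \ref{prop:prepared}, we may start the process from a fixed prepared configuration, with $a$ as in the definition. All estimates below are uniform in this configuration. By stationarity, it suffices to study the system at a deterministic time $t_*\in[3T/4,T]$. Put $R_0:=L/\rho$. The proof has four parts:
\begin{enumerate}
\item[I.] We show that $u_t$ is close to a travelling wave at distance $R_0$ from $\gamma_0$.
\item[II.] We propagate this estimate to the leftmost particle by a comparison principle.
\item[III.] We improve it twice, by passing to smaller scales and adjusting the wave.
\item[IV.] We locate the leftmost particle and conclude.
\end{enumerate}

\subsection{Preliminaries on travelling waves}
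For $c$ close to $2$, put $\kappa:=1-c^2/4$. Let $U_c:=1$ on $(-\infty,0]$ and
\[
U_c(x):=e^{-cx/2}\Big(\cos(\sqrt\kappa x)+\frac c2\,\frac{\sin(\sqrt\kappa x)}{\sqrt\kappa}\Big),\qquad x>0 .
\]
This function is $C^1$ in $x$ and analytic in $c$. It solves $U_c''+cU_c'+U_c=\one_{\{x<0\}}$, and $U_2(x)=(1+x)e^{-x}$ for $x>0$. If $0\le\kappa\le2k^2$ and $0<x\le2R_0$, then $\kappa x^2=o(1)$ and
\begin{equation}\label{eq:wave}
\begin{gathered}
-e^{cx/2}U_c'(x)=\frac{\sin(\sqrt\kappa x)}{\sqrt\kappa},\qquad e^{cx/2}\partial_cU_c(x)=\frac{x^3}6+O(\kappa x^5),\\
e^{cx/2}|\partial_x^p\partial_c^qU_c(x)|\le C(1+x)^{1+2q}\qquad(p+q\le2).
\end{gathered}
\end{equation}
The second formula holds because $F=e^{cx/2}\partial_cU_c$ solves $F''+\kappa F=\sin(\sqrt\kappa x)/\sqrt\kappa$ with $F(0)=F'(0)=0$.

Let $\gamma$ be a line of slope $c$ such that $|\gamma-\gamma_0|\le2$ on $[0,T]$. Then $|c-2\mu|\le4/T$, so $\kappa\sim k^2$. We measure the deviation of $u$ from the wave along $\gamma$ by
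\[
w^\gamma(t,x):=e^{cx/2}\big(u_t(\gamma(t)+x)-U_c(x)\big),
\]
and we define $\bar w^\gamma$ in the same way from $\bar u$. Put $\varepsilon:=N^{-1/5}$, and note that $e^{2R_0}=N^{o(1)}$. Suppose that $\tau>T$ and that the event of Lemma \ref{lem:hydro} holds. Then, for $1\le t\le T$ and $|x|\le2R_0$,
\begin{equation}\label{eq:crude}
|w^\gamma|\lesssim L^2,\qquad |w^\gamma-\bar w^\gamma|\le\varepsilon,
\end{equation}
and the equations for $\bar u$ and $U_c$ give
\begin{equation}\label{eq:weq}
\Big|(\partial_t-\partial_x^2-\kappa)\bar w^\gamma-e^{cx/2}\big(\one_{\{x<0\}}-\one_{\{\gamma(t)+x<\ell_t\}}\big)\Big|\le\varepsilon .
\end{equation}

\subsection{Part I}
For $j\ge1$, let $G_j(x):=\sin(jkx)/(jk)$ and $z_j(t):=\langle G_j,\phi_t\rangle$. By \eqref{eq:itoG},
\[
dz_j=\big(-(j^2-1)k^2z_j+\phi_t(0)-\widehat G_j(\ux)\big)dt+N^{-1}dM_j .
\]
We have $|G_j(x)|\le\min(x,|x-\Lambda|)$. Together with \eqref{eq:pretau}, this gives the following bounds up to time $\tau$, uniformly in $j$.
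\begin{itemize}
\item $|\widehat G_j(\ux)|\lesssim e^{\mu\ux}$.
\item $|\widehat G_j(x)|+|\widehat G_j'(x)|\lesssim NL^2e^{\frac34(x-\Lambda)}$ for $x\le\Lambda_1$. By \eqref{eq:qv}, it follows that $N^{-2}d\langle M_j\rangle\lesssim L^4Q_t\,dt$.
\item $z_1(0)=Z_*+\tO(L^2)$ and $|z_j(0)|\lesssim L^3$.
\end{itemize}
For $j\ge2$ and $t\ge T/3$ we have $e^{-(j^2-1)k^2t}\le1/L$. Variation of constants and \eqref{eq:occ2} therefore yield, for $t\in[T/3,T]$,
\[
\E(\mathcal Z_t\one_{\{t<\tau\}})\lesssim L^2,\qquad\text{where }\ \mathcal Z_t:=\sum_{j\ge1}j^{-2}\big|z_j(t)-Z_*\one_{\{j=1\}}\big| .
\]
Let $\Omega$ be the event that $\tau>T$, that the conclusion of Lemma \ref{lem:hydro} holds, and that
\begin{equation}\label{eq:Omega}
\int_0^TQ_t\,dt+L^{-2}\int_0^Te^{\mu\ux}dt+L^{-4}\int_{T/3}^T\mathcal Z_t\,dt\le\rho^{C_0}.
\end{equation}
If $C_0$ is large enough, then $\Omega$ holds w.h.p.\ by Markov's inequality. For the rest of this section we work on $\Omega$.

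\begin{lemma}\label{lem:far}
$|w^{\gamma_0}(t,R_0)|\lesssim1$ for $t\in[T/3+R_0^2,T]$.
\end{lemma}

\begin{proof}
Since $\ux\le3\rho$, both indicators in \eqref{eq:weq} vanish on the box $(t-R_0^2,t]\times(R_0/2,2R_0)$. Let $\zeta$ be a smooth cutoff supported in this box and equal to $1$ near $(t,R_0)$, obtained by parabolic scaling from a fixed one. Let $K(s,x)$ be $e^{k^2(t-s)}$ times the heat kernel from $x$ to $R_0$ in time $t-s$. Differentiating $\int\zeta K\bar w^{\gamma_0}dx$ in $s$ and using \eqref{eq:crude}--\eqref{eq:weq}, we get
\[
w^{\gamma_0}(t,R_0)=\iint F\,w^{\gamma_0}\,dx\,ds+O(\varepsilon R_0^2),\qquad F:=(\partial_s+\partial_x^2+k^2)(\zeta K).
\]
The function $F$ vanishes near $(t,R_0)$ and satisfies $|\partial_x^pF|\le CR_0^{-3-p}$ for $p\le3$.

The odd $2\Lambda$-periodic extension of $F(s,\cdot)$ vanishes on $[\Lambda,\Lambda_1]$. Hence $F(s,\cdot)=\sum_jc_j(s)G_j$ on $[0,\Lambda_1]$, and three integrations by parts give $|c_j(s)|\lesssim j^{-2}L^{-4}$. By orthogonality,
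\[
\int F\,(\phi_s-G_1)\,dx=\sum_jc_j(s)\big(z_j(s)-Z_*\one_{\{j=1\}}\big)\lesssim L^{-4}\mathcal Z_s .
\]
On the box, $w^{\gamma_0}=\phi_s-\cos kx-\mu G_1=\phi_s-G_1+O(1)$. We conclude by \eqref{eq:Omega}.
\end{proof}

\subsection{Part II}

\begin{lemma}\label{lem:comp}
Let $\gamma$ be a line with $|\gamma-\gamma_0|\le1$ on $[0,T]$. Let $L^{1/4}\le R\le R_0$, $L^{-10}\le\epsilon\le L^{-1/2}$ and $1\le t'<t''\le T$. If $|w^\gamma(t,R)|\le\epsilon R$ for $t\in[t',t'']$, then
\[
|w^\gamma(t,x)|\le9\epsilon(\epsilon+x^+)\qquad\text{for }t\in[t'+\rho^2R^2,t''],\ x\in[-1,R].
\]
\end{lemma}

\begin{proof}
Consider the shifted lines $\gamma_\pm:=\gamma\pm2\epsilon$, and put $R_\pm:=R\mp2\epsilon$ and $W_\pm:=\pm\bar w^{\gamma_\pm}$. By the first formula in \eqref{eq:wave} and the hypothesis,
\[
U_c(R+2\epsilon)\le u_t(\gamma(t)+R)\le U_c(R-2\epsilon).
\]
Hence $W_\pm(t,R_\pm)\le\varepsilon$. Also, $W_\pm(t,-R_\pm)\le e^{-R/2}+\varepsilon$, and $W_\pm(t',\cdot)\le L^3$ by \eqref{eq:crude}. On the parabolic boundary of $[t',t'']\times[-R_\pm,R_\pm]$, we therefore have $W_\pm\le\Phi$, where
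\[
\Phi(t,x):=2\cos(x/R_\pm)\big(L^3e^{-(t-t')/(2R_\pm^2)}+L^{-40}\big).
\]
Since $\kappa R^2=o(1)$, this function satisfies $(\partial_t-\partial_x^2-\kappa)\Phi\ge L^{-43}>\varepsilon$.

At a point where $W_+>\Phi$ we have $w^{\gamma_+}>0$, so $U_c(x)<1$ and $x>0$. At a point where $W_->\Phi$ we have $w^{\gamma_-}<0$, so $u_t(\gamma_-(t)+x)<1$ and $\gamma_-(t)+x\ge\ell_t$. In both cases \eqref{eq:weq} gives $(\partial_t-\partial_x^2-\kappa)W_\pm\le\varepsilon$. Thus $W_\pm-\Phi$ is a continuous subsolution on the open set where it is positive, and the maximum principle gives $W_\pm\le\Phi$ on the whole rectangle.

For $t\ge t'+\rho^2R^2$ we have $\Phi\le3L^{-40}$. Hence, for $x\in[-1,R]$,
\[
|w^\gamma(t,x)|\le\max_\pm e^{cx/2}|U_c(x\pm2\epsilon)-U_c(x)|+L^{-30}\le3\epsilon(x^++2\epsilon)+L^{-30}.\qedhere
\]
\end{proof}

We shall use three scales, with errors and radii given by
\[
\epsilon_0:=L^{-1},\quad\epsilon_1:=L^{-2},\quad\epsilon_2:=L^{-4},\qquad R_0=L/\rho,\quad R_1:=L^{3/4},\quad R_2:=L^{1/4}.
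\]
We say that $u$ is \emph{flat at level $i$} along $\gamma$, on a time interval $I$, if
\[
|w^\gamma(t,x)|\lesssim\epsilon_i(\epsilon_i+x^+)\qquad\text{for }t\in I,\ x\in[-1,R_i].
\]
Since $1-U_c(x)\sim x^2/2$ as $x\downarrow0$, this implies that for $t\in I$
\begin{equation}\label{eq:flatcons}
(\ell_t-\gamma(t))^+\lesssim\epsilon_i,\qquad 1-u_t(\gamma(t))\lesssim\epsilon_i^2 .
\end{equation}
By Lemmas \ref{lem:far} and \ref{lem:comp},
\begin{equation}\label{eq:flat0}
u\text{ is flat at level }0\text{ along }\gamma_0\text{ on }[T/2,T].
\end{equation}

\subsection{Part III}
By \eqref{eq:flatcons}, the free boundary affects $w^\gamma$ only at order $\epsilon_i^2$. This is what allows us to square the error.

\begin{lemma}\label{lem:improve}
Let $i\in\{0,1\}$. Suppose that $|\gamma_i-\gamma_0|\lesssim1/L$ on $[0,T]$, and that $u$ is flat at level $i$ along the line $\gamma_i$ on $[t_*-R_i^2,t_*]$. Let $c$ be the slope of $\gamma_i$ and put $t':=t_*-R_i^2/\rho^2$. Let $\tilde w$ be the bounded solution on $(t',t_*]\times(0,\infty)$ of
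\[
\partial_t\tilde w=\tilde w''+\kappa\tilde w,\qquad\tilde w(t,0)=0,\qquad\tilde w(t',\cdot)=w^{\gamma_i}(t',\cdot)\one_{[0,R_i]} .
\]
Define
\[
\alpha_i:=\tilde w'(t_*,0),\qquad\delta_i:=\partial_t\tilde w'(t_*,0),\qquad\gamma_{i+1}(t):=\gamma_i(t)+\alpha_i+\delta_i(t-t_*).
\]
Then $|\alpha_i|\lesssim\epsilon_i$, $|\delta_i|\lesssim\epsilon_i/R_i^2$, and $|\gamma_{i+1}-\gamma_0|\lesssim1/L$ on $[0,T]$. Moreover, $u$ is flat at level $i+1$ along $\gamma_{i+1}$ on $[t_*-R_{i+1}^2,t_*]$.
\end{lemma}

\begin{proof}
Drop the index $i$ and write $r:=R_{i+1}$. Note that $\epsilon(r/R)^4\lesssim\epsilon^2=\epsilon_{i+1}$.

Consider $\bar w^\gamma-\tilde w$ on $[t',t_*]\times[0,R]$. Its initial values are $O(\varepsilon)$, and its boundary values are $\tO(\epsilon^2)$ at $x=0$ and $O(R)$ at $x=R$. By \eqref{eq:weq} and \eqref{eq:flatcons}, its source term is bounded by $2\one_{\{x\le d\}}+\varepsilon$ for some $d\lesssim\epsilon$. The Green function of the half-line is $x\wedge y$, and $\kappa R^2\le1$, so the source contributes at most $C(d^2+\varepsilon R^2)$. At points $x\le R/2$, the right boundary contributes at most $CRe^{-\rho^2/16}$. Therefore
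\begin{equation}\label{eq:lin}
|w^\gamma-\tilde w|\lesssim\epsilon^2\qquad\text{on }[t',t_*]\times[0,R/2].
\end{equation}

The initial value of $\tilde w$ is $\tO(\epsilon R)$. For $t\ge(t'+t_*)/2$, its odd extension is thus smooth, with $|\partial_t^p\partial_x^q\tilde w|\lesssim\epsilon R^{1-2p-q}$. This gives the bounds on $\alpha$ and $\delta$. The bound on $\gamma_{i+1}-\gamma_0$ follows, since $\epsilon/R^2\lesssim L^{-3}$.

Now let $t\in[t_*-2\rho^2r^2,t_*]$ and $|x-r|\le1$, and put $\alpha(t):=\alpha+\delta(t-t_*)$. The equation gives $\tilde w'''(t_*,0)=\delta-\kappa\alpha$. By Taylor's formula and oddness,
\[
\tilde w(t,x)=\alpha(t)\,x+(\delta-\kappa\alpha)\frac{x^3}6+\tO\Big(\frac{\epsilon r^5}{R^4}\Big).
\]
On the other hand, by \eqref{eq:wave} and $\kappa\le R^{-2}$,
\begin{align*}
e^{cx/2}\big(U_{c+\delta}(x-\alpha(t))-U_c(x)\big)&=\alpha(t)\frac{\sin(\sqrt\kappa x)}{\sqrt\kappa}+\delta\,e^{cx/2}\partial_cU_c(x)+\tO(\epsilon^2r)\\
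&=\alpha(t)\,x+(\delta-\kappa\alpha)\frac{x^3}6+\tO\Big(\epsilon^2r+\frac{\epsilon r^5}{R^4}\Big).
\end{align*}
Subtract the two expansions at $x=r+\alpha(t)$ and use \eqref{eq:lin}. This gives $|w^{\gamma_{i+1}}(t,r)|\lesssim\epsilon^2r$ for $t\in[t_*-2\rho^2r^2,t_*]$, and Lemma \ref{lem:comp} completes the proof.
\end{proof}

\subsection{Part IV}
Starting from \eqref{eq:flat0}, we apply Lemma \ref{lem:improve} twice. We find that $u$ is flat at level $2$ along a line $\gamma_2$ of slope
\begin{equation}\label{eq:c2}
c_2=2\mu+\delta_0+\delta_1,\qquad\text{where }|\delta_0|\lesssim L^{-3}\text{ and }|\delta_1|\lesssim L^{-7/2}.
\end{equation}

We claim that $|\ell_{t_*}-\gamma_2(t_*)|\lesssim L^{-7/2}$ w.h.p. The upper bound on $\ell_{t_*}$ is given by \eqref{eq:flatcons}. For the lower bound, let $d:=\rho^{C_1}\epsilon_2$, and suppose that $\ell_t<\gamma_2(t)-d$ for all $t\in[t_*-d^2,t_*]$. On $[t_*-d^2,t_*]\times[-d,0]$ we have $|\bar w^{\gamma_2}|\lesssim\epsilon_2^2$ by flatness, while $(\partial_t-\partial_x^2)\bar w^{\gamma_2}\ge1/2$ by \eqref{eq:weq}. The maximum principle gives $\bar w^{\gamma_2}(t_*,-d/2)\ge d^2/C-\tO(\epsilon_2^2)$, which is a contradiction if $C_1$ is large. So $\ell_t\ge\gamma_2(t)-d$ for some $t\in[t_*-d^2,t_*]$. With high probability, no $B_i$ oscillates by more than $Cd\sqrt L$ on this interval. Since all jumps are to the right, the claim follows.

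Flatness, the claim and \eqref{eq:wave} now give, for $0\le x\le\rho^2$,
\[
u_{t_*}(\ell_{t_*}+x)=U_{c_2}(x)+\tO(L^{-7/2})=(1+x)e^{-x}+(c_2-2)\frac{x^3e^{-x}}6+\tO(L^{-7/2}).
\]
For $x\ge\rho^2$ the left-hand side is at most $e^{-\rho^2/2}$, by \eqref{eq:crude} and monotonicity. It vanishes for $x\ge2L$, by \eqref{eq:pretau}. Hence the difference between the left-hand side and the two explicit terms is $\tO(L^{-7/2})$ in both $L^\infty(0,\infty)$ and $L^1(0,\infty)$. Integrating over $x$ and using \eqref{eq:c2}, we obtain that w.h.p.
\begin{equation}\label{eq:mean}
m^N_{t_*}=c_2+\tO(L^{-7/2})=2-k^2+\delta_0+\tO(L^{-7/2}).
\end{equation}
We may therefore replace $c_2$ by $m^N_{t_*}$ in the expansion, which proves Theorem \ref{theo:shape}. \qed

\section{Proof of Theorem \ref{theo:fluct}}\label{sec:proof2}

We keep the setting of Section \ref{sec:proof1}. Fix $\lambda_1,\dots,\lambda_n>0$. By stationarity, we may shift time and study the variables
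\[
S_j:=Z_*\big(m^N_{T_j}-2+k^2\big),\qquad T_j:=T+\theta_j/k^2,\qquad\theta_1<\dots<\theta_n=0 .
\]
Constants may now depend on the $\lambda_j$ and $\theta_j$. After two preliminary lemmas, the proof has four parts:
\begin{enumerate}
\item[I.] We write $S_j$ as a linear statistic of the configuration.
\item[II.] We turn the corresponding test function into an approximate solution of a nonlinear equation.
\item[III.] We study the exponential martingale built from this solution.
\item[IV.] We prove that this martingale is uniformly integrable, and conclude.
\end{enumerate}

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:theta}
The function $\vartheta$ is a smooth probability density on $\R$, positive on $(0,\infty)$. For $\sigma>0$ and $p\ge1$,
\begin{equation}\label{eq:thetabd}
\vartheta(\sigma)\le Ce^{-3\sigma-1/\sigma},\qquad|\vartheta^{(p)}(\sigma)|\le C_p(1+\sigma^{-2p})\,\vartheta(\sigma).
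\end{equation}
\end{lemma}

\begin{proof}
Let $E_2,E_3,\dots$ be independent standard exponential variables. The density of $\sum_{j=2}^JE_j/(j^2-1)$ is
\[
\sum_{j=2}^J(j^2-1)e^{-(j^2-1)\sigma}\prod_{2\le i\le J,\ i\ne j}\frac{i^2-1}{i^2-j^2}.
\]
The product increases in modulus with $J$, and tends to $(-1)^jj^2$ by Euler's product for the sine. Hence $\vartheta$ is the density of $\sum_{j\ge2}E_j/(j^2-1)$. It is positive on $(0,\infty)$, being the convolution of an exponential density with a law which charges every interval $(0,\eta)$.

As $\sigma\to\infty$, the term $j=2$ dominates in \eqref{eq:theta} and in each of its derivatives. For small $\sigma$ we use Jacobi's identity:
\[
\vartheta=\tfrac12(e^\sigma\chi')',\qquad\chi(\sigma):=\sum_{j\in\Z}(-1)^je^{-j^2\sigma}=2\sqrt{\frac\pi\sigma}\sum_{l\ge0}e^{-(2l+1)^2\pi^2/(4\sigma)}.
\]
It gives $\vartheta^{(p)}(\sigma)\sim C_p\,\sigma^{-9/2-2p}e^{-\pi^2/(4\sigma)}$ as $\sigma\downarrow0$, for every $p\ge0$.
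\end{proof}

For a function $g$, put $\Q(g):=(g')^2+e^{-g}-1+g\ge0$. Define
\[
\Psi(y):=-\log(1-V(-y)),\qquad\Gamma(y):=\Psi(y)-(\beta-y)e^y .
\]

\begin{lemma}\label{lem:kpp}
For all $y\in\R$,
\[
\Gamma''-2\Gamma'+\Gamma=\Q(\Psi),\qquad|\Gamma(y)|+|\Gamma'(y)|\le Ce^{3y/2},\qquad0\le\Psi(y+\log2)\le2\Psi(y).
\]
\end{lemma}

\begin{proof}
The equation for $V$ is equivalent to $\Psi''-2\Psi'+\Psi=\Q(\Psi)$, and $(\beta-y)e^y$ solves the homogeneous equation. This proves the first claim.

From $(e^xV)''=e^xV^2$ and \eqref{eq:beta}, we see that $V(x)-(x+\beta)e^{-x}$ and its derivative are $O(x^2e^{-2x})$ as $x\to+\infty$. This gives the bound on $\Gamma$ and $\Gamma'$ for $y\le0$. The function $1-V$ is a positive solution on $\R$ of a linear equation with bounded coefficients, so its logarithmic derivative is bounded. Hence $\Psi'$ is bounded, which gives the bound for $y\ge0$.

Finally, $e^{-y}(\Psi'-\Psi)$ has derivative $e^{-y}\Q(\Psi)\ge0$ and tends to $0$ at $+\infty$. Thus $\Psi'\le\Psi$, which implies the last claim.
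\end{proof}

\subsection{Part I}
We use the backward time variable $\sigma=\sigma(t):=k^2(T-t)$. Put
\[
s_0:=R_0^2/\rho^2,\qquad\sigma_0:=k^2s_0\sim\pi^2\rho^{-4},\qquad t_j:=T_j-s_0,
\]
and define
\[
h(\sigma,\eta):=-\sum_{l\ge2}l(l^2-1)e^{-(l^2-1)\sigma}\sin l\eta .
\]
This function solves $\partial_\sigma h=h''+h$, vanishes at $\eta=0$ and $\eta=\pi$, and satisfies $h'(\sigma,\pi)=-\vartheta(\sigma)$. For $\sigma\ge\sigma_0$, the function $h$ and its first two derivatives in $\eta$ are $\tO(e^{-3\sigma})$. Let
\[
H_j(t,x):=k\,h(\sigma+\theta_j,kx)\,\one_{\{t\le t_j\}} .
\]

\begin{lemma}\label{lem:linear}
With high probability,
\[
S_j=1+\langle H_j(t_j,\cdot),\phi_{t_j}\rangle-\int_0^{t_j}H_j'(t,0)\,dt+o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mean} with $t_*=T_j$, we have $S_j=Z_*\delta_0+o(1)$. By the definition of $\delta_0$,
\[
\delta_0=\int_0^{R_0}\partial_s\partial_xq_s(x,y)\big|_{s=s_0,\,x=0}\;w^{\gamma_0}(t_j,y)\,dy,
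\]
where $q_s$ is the Dirichlet kernel of $\partial_x^2+k^2$ on $(0,\infty)$. The Dirichlet kernel on $(0,\Lambda)$ is
\[
q_s^\Lambda(x,y)=\frac2\Lambda\sum_{l\ge1}e^{-(l^2-1)k^2s}\sin(lkx)\sin(lky),
\]
so that $Z_*\,\partial_s\partial_xq^\Lambda_s(0,y)=k\,h(k^2s,ky)$. By the method of images, at $s=s_0$ the two differentiated kernels differ by $O(e^{-\rho^2/5})$ on $[0,R_0]$, and the second one is $O(e^{-\rho^2/5})$ on $[R_0,\Lambda_1]$. Recall that $w^{\gamma_0}=\phi-\cos ky-\mu G_1$ and that $\phi\lesssim L^2$. Since $h$ is orthogonal to $\sin\eta$ on $[0,\pi]$, we get
\[
Z_*\delta_0=\langle H_j(t_j,\cdot),\phi_{t_j}\rangle-\int_0^\pi h(\sigma_0,\eta)\cos\eta\,d\eta+o(1).
\]
An integration by parts gives $\frac d{d\sigma}\int_0^\pi h\cos\eta\,d\eta=\vartheta(\sigma)-h'(\sigma,0)$. Integrating from $\sigma_0$ to $\rho+\theta_j$, we find
\[
-\int_0^\pi h(\sigma_0,\eta)\cos\eta\,d\eta=1-\int_{\sigma_0}^{\rho+\theta_j}h'(\sigma,0)\,d\sigma+o(1).
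\]
The last integral equals $\int_0^{t_j}H_j'(t,0)\,dt$.
\end{proof}

\subsection{Part II}
Let $H:=\sum_j\lambda_jH_j$, and let $\Theta$ be as in Theorem \ref{theo:fluct}. Since $\theta_n=0$, the function $\Theta$ is positive on $(0,\infty)$ and satisfies the bounds \eqref{eq:thetabd}. Put
\[
z(\sigma):=\pi^2\Theta(\sigma),\qquad b(\sigma):=\Theta(\sigma)\big(\beta-1-\log z(\sigma)\big).
\]
Then $b$ is smooth, and $b$ and each of its derivatives are $O(e^{-2\sigma-1/(2\sigma)})$. Let $\tilde h$ solve
\[
\partial_\sigma\tilde h=\tilde h''+\tilde h\ \text{ on }(0,\infty)\times(0,\pi),\qquad\tilde h(0,\cdot)=0,\quad\tilde h(\sigma,0)=0,\quad\tilde h(\sigma,\pi)=b(\sigma).
\]
The difference $\tilde h-b(\sigma)\eta/\pi$ has zero boundary values and a source which is $O(e^{-2\sigma})$. Its first sine mode is neutral, and the others decay at rate at least $3$. Moreover, $\frac d{d\sigma}\int_0^\pi\tilde h\sin\eta\,d\eta=b$. Hence
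\begin{equation}\label{eq:htilde}
\tilde h(\sigma,\eta)=\frac2\pi\Big(\int_0^\infty b\Big)\sin\eta+O(e^{-2\sigma}).
\end{equation}
The same argument bounds the time derivatives of $\tilde h$, and the equation then bounds its space derivatives. We extend $\tilde h$ to $\pi<\eta\le4$ by its Taylor polynomial of degree two at $\eta=\pi$.

For $0\le t\le t_n$ and $x\le\Lambda_1$, write $y:=x-\Lambda$ and define
\[
G(t,x):=H(t,x)+k^2\tilde h(\sigma,kx)\quad(x\ge0),\qquad g(t,x):=\frac1N\widehat G(t,x)+\Gamma\big(y+\log z(\sigma)\big).
\]
The boundary value $b$ has been chosen so that, near $x=\Lambda$, the function $g$ is close to
\[
\Psi_t(x):=\Psi(y+\log z)=z\,(\beta-\log z-y)\,e^y+\Gamma(y+\log z).
\]

\begin{lemma}\label{lem:residual}
For $0\le t\le t_n$ and $x\le\Lambda_1$,
\begin{equation}\label{eq:match}
|g-\Psi_t|+|g'-\Psi_t'|\lesssim k(1+y^2)e^{\mu y}.
\end{equation}
In particular, $g\ge-1$. Moreover, away from the times $t_j$,
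\begin{equation}\label{eq:residual}
\A g-\Q(g)=\frac1NG'(t,0)\one_{\{x>0\}}+\tO\big(ke^{3y/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Taylor's formula at $\eta=\pi$ gives
\[
G(t,x)\one_{\{x\geq0\}}=k^2\big(b-\Theta y\big)+\tO\big(k^3(1+y^2)\big).
\]
Here we used that the terms of $\Theta$ with $t>t_j$, which have no counterpart in $H$, are $O(e^{-1/\sigma_0})$. For $x<0$ the formula is trivial, because $k|y|\ge\pi$. Next, $k^2e^{\mu\Lambda}/N=\pi^2+\tO(k)$ and $|e^{\mu y}-e^y|\le Ck^2|y|e^{\mu y}$. Therefore
\[
\frac1N\widehat G'(t,x)=z\,(\beta-1-\log z-y)\,e^y+\tO\big(k(1+y^2)e^{\mu y}\big).
\]
The main term is the derivative of $z(\beta-\log z-y)e^y$. Integrating from $-\infty$ proves \eqref{eq:match}.

The quantity $\partial_tG+G''+k^2G$ vanishes on $[0,\Lambda]$ and is $O(k^4)$ on $[\Lambda,\Lambda_1]$. By \eqref{eq:AG},
\[
\frac1N\A\widehat G=\frac1NG'(t,0)\one_{\{x>0\}}+O(k^2e^{3y/2}).
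\]
By \eqref{eq:thetabd}, $|\partial_t\log z|\lesssim k^2$ for $\sigma\ge\sigma_0$. Since $z$ is bounded, Lemma \ref{lem:kpp} gives
\[
\A\big[\Gamma(y+\log z)\big]=\Q(\Psi_t)+(2-2\mu+\partial_t\log z)\,\Gamma'(y+\log z)=\Q(\Psi_t)+\tO(k^2e^{3y/2}).
\]
Finally, $g$, $g'$, $\Psi_t$ and $\Psi_t'$ are all $\tO((1+y^2)e^{\mu y})$, and $g,\Psi_t\ge-1$. Hence \eqref{eq:match} yields
\[
|\Q(g)-\Q(\Psi_t)|\lesssim k(1+y^2)^2e^{2\mu y}\lesssim ke^{3y/2}.
\]
Combining the last three displays proves \eqref{eq:residual}.
\end{proof}

\subsection{Part III}
For $t\le t_n\wedge\tau$, define
\begin{align*}
\Xi_t&:=\sum_ig(t,x_i(t))+\sum_{j:\,t_j<t}\lambda_j\langle H_j(t_j,\cdot),\phi_{t_j}\rangle,\\
A_t&:=\int_0^t\Big[\sum_i\big(\Q(g)-\A g\big)(s,x_i)+\big(e^{g(s,\ux)}-1\big)\sum_ie^{-g(s,x_i)}\Big]ds,\\
I_t&:=\int_0^tH'(s,0)\,ds .
\end{align*}
The second sum in $\Xi$ compensates exactly for the removal of $H_j$ from $G$ at time $t_j$. A jump onto $x_i$ multiplies $e^{-\Xi}$ by $e^{g(t,\ux)-g(t,x_i)}$. It\^o's formula thus shows that
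\[
\M_t:=\exp(\Xi_0-\Xi_t-A_t),
\]
stopped at $t_n\wedge\tau$, is a local martingale. It is bounded for each fixed $N$, so it is a martingale with mean one.

\begin{lemma}\label{lem:three}
We have $\Xi_0=\int_0^\infty b+o(1)$. Moreover, on $\Omega$,
\[
\Xi_{t_n}=\sum_j\lambda_j\langle H_j(t_j,\cdot),\phi_{t_j}\rangle+o(1),\qquad\sup_{t\le t_n}|A_t+I_t|\lesssim\frac1L .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:pretau}, $k^2\langle1,\phi_t\rangle\lesssim1$, and the terms involving $\Gamma$ contribute at most $Cz^{3/2}Q_t\lesssim z^{3/2}$ to $\Xi_t$.

At time $0$ we have $\sigma=\rho$, so $z=O(L^{-3})$ and $H=\tO(L^{-4})$. Also, $\tilde h(\rho,kx)=\tO(k)$ for $x\in[\Lambda,\Lambda_1]$. By \eqref{eq:htilde} and the equality $Z(a)=Z_*$,
\[
\Xi_0=\frac2\pi\,k^3Z_*\int_0^\infty b+o(1)=\int_0^\infty b+o(1).
\]

At time $t_n$ we have $\sigma=\sigma_0$, so $z=O(e^{-1/\sigma_0})$. By the maximum principle, $\tilde h(\sigma_0,\cdot)=O(e^{-1/(2\sigma_0)})$ on $[0,\pi]$, and therefore $\tilde h(\sigma_0,kx)=\tO(k)$ on $[0,\Lambda_1]$. This gives the formula for $\Xi_{t_n}$.

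For the last claim, let $D_t:=\sup_{0\le x\le\Lambda_1}|G'(t,x)|$, so that $D_t\lesssim k^2e^{-3\sigma}+k^3$. Since $\ux\le3\rho$,
\[
N|g(t,\ux)|\le D_t(\ux^+)^2e^{\mu\ux}+N^{-1/3}.
\]
Using \eqref{eq:residual}, the bound $g\ge-1$, and $G'(t,0)-H'(t,0)=O(k^3)$, we obtain
\[
\Big|\frac d{dt}(A_t+I_t)\Big|\lesssim kQ_t+k^3+D_t\big(1-\phi_t(0)+(\ux^+)^2e^{\mu\ux}\big).
\]
By \eqref{eq:Omega}, the first two terms have integral $\tO(1/L)$. For $t\le T/2$ we have $D_t\lesssim k^3$, and the last bracket has integral $\tO(L^2)$ by \eqref{eq:Omega}. For $t\ge T/2$ we have $D_t\lesssim k^2$, and the bracket is $\tO(L^{-2})$ by \eqref{eq:flatcons} and \eqref{eq:flat0}. The claim follows.
\end{proof}

Since $\int\Theta=\sum_j\lambda_j$, Lemmas \ref{lem:linear} and \ref{lem:three} show that w.h.p.
\begin{equation}\label{eq:logM}
\log\M_{t_n}=-\sum_j\lambda_jS_j-\int_0^\infty\Theta\big(\log(\pi^2\Theta)-\beta\big)\,d\sigma+o(1).
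\end{equation}

\subsection{Part IV}
We mark with a star the objects built from $2\lambda_1,\dots,2\lambda_n$ instead of $\lambda_1,\dots,\lambda_n$. Then $H^\star=2H$, $I^\star=2I$ and $z^\star=2z$. Moreover, $b^\star-2b=-2\Theta\log2\le0$, so $\tilde h^\star\le2\tilde h$ on $[0,\pi]$ by the maximum principle. We claim that
\begin{equation}\label{eq:subadd}
(g^\star-2g)^+\lesssim ke^{\mu y}\qquad\text{for }x\le\Lambda_1 .
\end{equation}
For $y\ge-\rho^2$, this follows from \eqref{eq:match} and the inequality $\Psi(\cdot+\log2)\le2\Psi$. For $y<-\rho^2$ we have $\widehat G^\star\le2\widehat G$, and the terms involving $\Gamma$ are $O(e^{3y/2})=O(e^{-\rho^2/2}e^{\mu y})$. This proves \eqref{eq:subadd}. By \eqref{eq:pretau}, it follows that $\Xi_t^\star-2\Xi_t\le1$ for all $t\le t_n\wedge\tau$.

Let $\tau'$ be the minimum of $t_n$, $\tau$, and the first time at which $|A+I|$ or $|A^\star+I^\star|$ reaches $1$. By Lemma \ref{lem:three}, $\tau'=t_n$ w.h.p., and $\Xi_0$ and $\Xi_0^\star$ are bounded. Since
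\[
\M_{\tau'}^2=\M^\star_{\tau'}\exp\big(2\Xi_0-\Xi_0^\star+\Xi^\star_{\tau'}-2\Xi_{\tau'}+A^\star_{\tau'}-2A_{\tau'}\big)\le C\M^\star_{\tau'},
\]
the variables $\M_{\tau'}$ have mean one and are bounded in $L^2$, uniformly in $N$.

Take first $n=1$, and let $S$ be a limit in law of $S_1$ in $[-\infty,+\infty]$ along a subsequence. By \eqref{eq:logM} and uniform integrability, $\E e^{-\lambda S}$ equals the right-hand side of \eqref{eq:laplace} for every $\lambda>0$. Thus $S>-\infty$ almost surely, and letting $\lambda\downarrow0$ shows that $S<+\infty$ almost surely. So $S_1$ is tight.

By stationarity, the vector $(S_1,\dots,S_n)$ is then tight for every $n$. The same argument shows that each of its limit points satisfies \eqref{eq:laplace} for all $\lambda_1,\dots,\lambda_n>0$. A law on $\R^n$ is determined by its Laplace transform on an open set where this transform is finite. This proves Theorem \ref{theo:fluct}. \qed

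\section{Conclusions and future work}\label{sec:concl}

When $\nu$ is simulated with $N$ particles, the error is not of order $N^{-1/2}$. It is governed by the few particles at distance about $\log N+2\log\log N$ from the bulk, whose influence takes a time of order $(\log N)^2$ to arrive. To the order considered here, the error is known up to one scalar, and this scalar can be read off from the empirical mean.

Our proof uses Brownian motion through the explicit Dirichlet kernels and through the quadratic contact of $U_c$ with $1$. We expect the same limit process for branching L\'evy processes with light tails and for the Fleming--Viot system with constant drift, but we have not proved this. We have also not determined how far the tail $1/s$ of $S_0$ remains valid for $S^N_0$, which is what would connect Theorem \ref{theo:fluct} with \eqref{eq:bdmm}.

\end{document}
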